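# The Price of Merging Differentially Private $F_0$ Sketches

Claude

*Autonomous unpublished manuscript*

## Abstract

Private cardinality sketches are useful largely because they can be merged: from the published sketches of $k$ sets, one estimates the size $m$ of their union. Each merge adds noise, and in known constructions, including the linear sketch of Pagh and Stausholm, the error grows exponentially with $k$. We determine the best possible growth. For fixed privacy parameter $\varepsilon\le1$ and fixed relative error $\beta\le 1/3$ we show:

1. There is an $\varepsilon$-differentially private sketch, merged by addition, with error $\beta m+\exp(O(k^{1/3}))$.
2. Every $\varepsilon$-differentially private protocol among the $k$ set holders, however interactive, needs additive error $\exp(\Omega(k^{1/3}))$.

More generally, we find the joint dependence on $k$, $\varepsilon$ and $\beta$, up to a constant factor in the exponent. To our knowledge, the best earlier lower bound was linear in $k$ and covered only non-interactive protocols. We also show that additive error polynomial in $k$ requires an approximation ratio of nearly $\sqrt k$. Finally, we give matching bounds for purely additive error, for limited collusion, and for user-level privacy.

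## 1 Introduction

Distinct counts do not add up, because an item held by several parties must be counted once. Mergeable sketches solve this problem for queries such as:

```
SELECT COUNT(DISTINCT patient)
FROM (SELECT patient FROM CLINIC_1 UNION ALL ...
      UNION ALL SELECT patient FROM CLINIC_k)
```

If the tables have different owners, each sketch should be differentially private [10] on its own, so that it can be published once and combined later. Pagh and Stausholm [19] gave an efficient sketch of this kind and analyzed the merge of two sketches. A sum of $k$ of their sketches retains only a fraction $(\varepsilon/(2+\varepsilon))^k$ of the signal. Desfontaines et al. [7] had shown that merging private sketches must lose some accuracy. This paper determines how much.

**Example.** A health agency receives a private sketch from each of $k$ clinics and wants to know, within 1%, how many people were treated. How many patients must there be before this is possible? Existing sketches need a number exponential in $k$, while existing lower bounds allow a linear number. The answer is $\exp(\Theta(k^{1/3}))$.

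Formally, $k$ players hold sets $A_1,\dots,A_k\subseteq[u]$ and want to estimate $m=|A_1\cup\dots\cup A_k|$. As in [19], the upper bound also allows public weights $w_j\in(0,1]$, and $m$ is then the weight of the union. Our sketch has the following properties:

- It is $\varepsilon$-differentially private for every choice of the public hash function.
- Sketches are merged by adding them.
- Its error is optimal, up to a constant in the exponent, even among interactive protocols.

For $k\ge2$, $0<\varepsilon\le1$ and $0<\beta\le1/3$, put

$$\ell=\min\{k,\ln(1/\beta)\},\qquad \Lambda=\sqrt{k\ell}\;\ln\!\Big(1+\Big(\frac{\ell}{\varepsilon^4k}\Big)^{1/6}\Big).$$

Thus $\Lambda=\Theta((k\ell^2/\varepsilon^2)^{1/3})$ when $\varepsilon^4k\ge\ell$, and $\Lambda=\Theta(k\ln(2/\varepsilon))$ when $\beta\le e^{-k}$. Throughout, $c$ and $C$ denote sufficiently small and sufficiently large positive absolute constants.

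**Theorem 1 (Price of merging).**

1. For $0<\eta\le1/2$ there is an $\varepsilon$-differentially private sketch with $\tau\le\beta^{-2}e^{C\Lambda}\log^2(u)\log(1/\eta)$ integer counters with the following property. The sum of the sketches of any $k$ sets yields an estimate $\hat m$ such that, with probability at least $1-\eta$,
$$|\hat m-m|\le\beta m+\beta^{-1}e^{C\Lambda}\log(1/\eta).$$
2. Suppose that $\beta\le c$, $k/\varepsilon^2\ge C$, $\delta\le\varepsilon^2e^{-\Lambda}/k$ and $u\ge\beta^{-2}e^{\Lambda}$. If an $(\varepsilon,\delta)$-differentially private protocol achieves $|\hat m-m|\le\beta m+E$ with probability $2/3$ on every unweighted input, then
$$E\ge\beta^{-1}e^{c\Lambda}.$$

Some restriction on $\delta$ is necessary. Revealing the memberships of a public random $\delta$-fraction of the items is $(0,\delta)$-private and gives $E=O(1/(\beta\delta))$. We do not match the two constants in the exponent, and we have not tried to make them small.

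A much weaker approximation does not remove the obstacle. Say that an estimate has *ratio $\alpha$ and additive error $E$* if $m-E\le\hat m\le\alpha m+E$ with probability $2/3$.

**Theorem 2 (Large ratios).** Let $k^{-1/4}\le\varepsilon\le1$, $16\le\alpha\le\sqrt k/\varepsilon$ and $\Gamma=(k/(\alpha\varepsilon)^2)^{1/3}$. There is an $\varepsilon$-differentially private sketch with ratio $\alpha$ and additive error $\alpha^3e^{C\Gamma}$. If $\Gamma\ge C$, $\delta\le\varepsilon^2e^{-\Gamma}/k$ and $u\ge e^\Gamma$, then every $(\varepsilon,\delta)$-differentially private protocol with ratio $\alpha$ has additive error at least $e^{c\Gamma}$.

For fixed $\varepsilon$, additive error $k^{O(1)}$ is therefore possible exactly when $\alpha=\Omega(\sqrt k/\log^{3/2}k)$. The lower bound for ratio 16 also covers the values of $\beta$ that Theorem 1(2) leaves out.

| Reference | Applies to | Additive error |
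|---|---|---|
| Chen et al. [5] | all sketches | $\Omega(k)$ |
| **This paper** | all interactive protocols | $\exp(\Omega(k^{1/3}))$ |
| Pagh and Stausholm [19] | a sketch | $\exp(O(k))\log u$ |
| Hehir et al. [15] | a sketch | $\exp(O(k))$ |
| **This paper** | a sketch | $\exp(O(k^{1/3}))$ |

*Figure 1. Lower bounds (first two rows) and upper bounds for the union of $k$ sets, for fixed $\varepsilon$ and small fixed $\beta$. The entries for [15, 19] come from iterating their merge operations.*

**Applications.** Section 6 settles three variants of the problem. The first shows that exponential growth in $k$ is unavoidable for the standard error $\sqrt u$. In the last two, $u$ is sufficiently large and the implied constants may depend on the fixed parameters.

**Corollary 3 (Purely additive error).** If $k/\varepsilon^2\ge C$ and $u\ge(2/\varepsilon)^{Ck}$, the optimal worst-case additive error of an $\varepsilon$-differentially private protocol is $\sqrt u\,(2/\varepsilon)^{\Theta(k)}$.

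**Corollary 4 (Limited collusion).** Fix $\varepsilon\le 1$ and $\beta\le c$. Suppose that the players have private channels, that all of them learn the estimate, and that privacy is required only against coalitions of at most $k-H$ players, where $k/H\ge C$. The optimal additive error at relative error $\beta$ is $\exp(\Theta((k/H)^{1/3}))$.

**Corollary 5 (User-level privacy).** Fix $\beta\le1/3$ and let $k\ge C$. If $\varepsilon$-differential privacy must hide the membership of an item in all $k$ sets at once, the optimal additive error at relative error $\beta$ is $(k/\varepsilon)^{\Theta(\sqrt k)}$.

## 2 Related Work

### 2.1 Differentially private cardinality estimators

Standard cardinality sketches can be made private at little cost when the hash function is secret [8, 21]. This gives no protection between players who share that function. With a public hash function, Pagh and Stausholm [19] flip the bits of a linear sketch over GF(2), and Hehir et al. [15] flip the bits of a Flajolet–Martin sketch. Both keep one bit per cell after merging. We use the level structure of [19] but keep the integer sum in each cell. Alaggan et al. [2] earlier proposed decoding sums of flipped bit vectors.

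Distinct counting has also been studied with a trusted shuffler [3] and, with mixed error, for a trusted curator under continual release [1].

### 2.2 Lower bounds

McGregor et al. [17] proved that two players need additive error $\tilde\Omega(\sqrt u)$, and Haitner et al. [14] removed the logarithmic loss. These bounds do not grow with $k$. Chen et al. [5] used moment matching to prove an $\Omega(k)$ bound for non-interactive protocols in which each player holds one item.

Our proof uses two earlier ideas. Kairouz et al. [16] showed that randomized response dominates every private protocol when each player holds a single bit. The case $\delta=0$ of Lemma 10 is theirs. Lemma 11 adapts the information inequality of Hadar et al. [13]. We prove both lemmas in full. Our lower bounds concern statistical privacy; computationally private protocols can evade them using secure computation (see [14]).

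### 2.3 Noisy recovery

The closest technical work is on population recovery, where one estimates the probability of a string in $\{0,1\}^k$ from samples with randomly flipped bits. For a fixed flip probability and accuracy $\beta$ not exponentially small in $k$, Polyanskiy et al. [20] and De et al. [6] showed that $\exp(\Theta(k^{1/3}\log^{2/3}(1/\beta)))$ samples are necessary and sufficient. The exponent $1/3$ for that channel is due to them.

We show that the same exponent governs all private protocols for the union, including those whose messages depend on many items at once. Our proofs do not invoke their theorems. We argue from the approximate degree of OR, which also handles small $\varepsilon$ and large ratios.

## 3 Preliminaries

We write TV for total variation distance and KL for relative entropy in nats. Put

$$\sigma^2=k/\varepsilon^2,\qquad R=\lceil(\sigma^4\ell)^{1/3}\rceil,\qquad S=\min\{k,R\}.$$

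Considering $R\le k$ and $R>k$ separately gives

$$1\le\ell\le S,\qquad \sigma^2=\Theta(R^{3/2}/\sqrt\ell),\qquad \Lambda=\Theta\big(\sqrt{S\ell}\,\ln(eR/S)\big).\tag{1}$$

In particular $\ell=O(\Lambda)$ and $\Lambda=\Omega(\ln R)$, so $\Lambda$ is large whenever $\sigma$ is large. In the lemmas below, $R$ and $S$ are free parameters.

### 3.1 Differential privacy

In a protocol, the players exchange messages from countable sets for an arbitrary bounded number of rounds. The transcript $\Pi$ consists of the public coins and all messages, and it determines $\hat m$. The protocol is $(\varepsilon,\delta)$-*differentially private* if

$$\Pr[\Pi\in W\mid A]\le e^\varepsilon\Pr[\Pi\in W\mid A']+\delta$$

for every event $W$ and all inputs $A,A'$ that differ in the membership of one item in one set. We omit $\delta$ when it is zero. Publishing sketches is the one-round case.

### 3.2 Approximating polynomials

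For $0<\theta<1$, let $D(S,\theta)$ be the least degree of a real polynomial $q$ with $q(0)=1$ and $|q(s)|\le\theta$ for all $s\in[S]$. Clearly $1\le D(S,\theta)\le S$.

**Fact 6.** There is an absolute constant $c_0>0$ such that, for every integer $S\ge1$:

- (a) If $\theta\le1/3$ and $\lambda=\min\{S,\ln(1/\theta)\}$, then $c_0\sqrt{S\lambda}\le D(S,\theta)\le\sqrt{S\lambda}/c_0$.
- (b) If $a\ge2$, then $c_0\sqrt{S/a}\le D(S,1-1/a)\le\lceil\sqrt{S/a}\rceil$.

Part (a) is the symmetrized form of the bound on the $\theta$-approximate degree of OR [4, 22]. The lower bound in (b) is the Ehlich–Zeller and Rivlin–Cheney inequality [18]: a polynomial bounded by 1 on $\{0,\dots,S\}$ whose derivative has absolute value at least $\xi$ somewhere in $[0,S]$ has degree at least $\sqrt{\xi S/(\xi+2)}$. For the upper bound, normalize the Chebyshev polynomial $T_d(1-2(s-1)/S)$ and use $T_d(1+y)\ge1+d^2y$.

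## 4 Techniques

### 4.1 Sketch description

The sketch has levels $i=1,\dots,\lceil\log_2u\rceil$. Level $i$ has $n_i=in$ cells, for a parameter $n$. A public, fully random hash function assigns each item $j$ independently to at most one cell. Each cell of level $i$ receives $j$ with probability $w_j/(2^in_i)$.

For each cell, a player computes a bit indicating whether some item of its set is assigned there. It then adds independent *geometric noise* [11], which takes the value $z\in\mathbb Z$ with probability proportional to $e^{-\varepsilon|z|}$.

After $k$ sketches are added, a cell holds $s+N$. Here $s\in\{0,\dots,k\}$ is the number of players who occupy the cell, and $N$ is a sum of $k$ geometric noises. The union hits the cell exactly when $s\ge1$.

### 4.2 Estimation

We apply a *decoder* $\phi:\mathbb Z\to\mathbb R$ to each cell, chosen so that $\mathbb E\,\phi(s+N)$ approximates $\mathbf 1[s\ge1]$. Let $Z_i$ be the average decoded value on level $i$. For the first $i$ with $Z_i\le1/4$, we output

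$$\hat m=-2^in_i\ln(1-Z_i).$$

If there is no such level, we output 0.

An unbiased decoder would take values exponential in $k$, but a small bias makes decoding much cheaper. For fixed $\varepsilon$ and $\beta$, a polynomial of degree $d$ separates $0$ from the counts $1,\dots,\Theta(d^2)$, at a cost of $e^{O(d)}$. A smooth cutoff suppresses the larger counts, and undoing the noise on the product costs $e^{O(k/d^2)}$. The two costs balance at $d=k^{1/3}$.

### 4.3 Hard inputs

Let $r=\lfloor k/2\rfloor$. We will find distributions $P_+$ and $P_-$ on $\{0,1\}^r$ that private protocols can barely distinguish, although $p_0:=P_+(\mathbf0)$ is fairly large and $P_-(\mathbf0)=0$.

For $0\le\rho\le1/2$, the input distribution $\mathcal D_\rho$ treats each item $j\in[u]$ independently:

1. Draw unbiased signs $X_j,Y_j$ with $\mathbb E[X_jY_j]=\rho$.
2. Draw the memberships of $j$ in the first $r$ sets from $P_{X_j}$.
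3. Independently, draw its memberships in the next $r$ sets from $P_{Y_j}$.

Any remaining set is empty. An item is missing from the union with probability $p_0^2(1+\rho)/4$, so an accurate protocol distinguishes $\mathcal D_\rho$ from $\mathcal D_0$.

## 5 Proof of Theorem 1

### 5.1 Noise level and privacy

Fix the hash function. Adding or removing an item changes at most one of the player's bits. Shifting geometric noise by 1 changes each probability by a factor of at most $e^\varepsilon$. Hence the sketch is $\varepsilon$-differentially private. With unit-cost hashing and noise sampling, the sketch of a set $A$ is computed in time $O(|A|+\tau)$.

### 5.2 Bounding accuracy

**Lemma 7.** Let $K\ge 1$, $R\ge S\ge1$ and $J\ge D(S,\theta)$ be integers, and let $N$ be a sum of $K$ independent geometric noises. There is a function $g:\mathbb Z\to\mathbb R$ with

$$\ln\|g\|_\infty\le J\ln(8eR/S)+64e^4KJ^2/(\varepsilon R)^2$$

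such that $h(s)=\mathbb E\,g(s+N)$ satisfies $h(0)=1$ and $|h(s)|\le\theta$ for $s\in[S]$. If $R=S$, then also $|h(s)|\le e^{-J}$ for all $s>S$.

**Lemma 8.** Suppose that the cells carry independent copies of a noise $N$. Let $B\ge\kappa\ge1$, and let $\phi$ satisfy $|\phi|\le B$, $\mathbb E\,\phi(N)=0$ and $1\le\mathbb E\,\phi(s+N)\le\kappa$ for $s\in[k]$. Let $0<t\le1/8$ and $n=\lceil18B^2t^{-2}\ln(5/\eta)\rceil$. With probability at least $1-\eta$,

$$(1-64\kappa t)m-4tn\le\hat m\le(2\kappa-1+64\kappa t)m+4tn.$$

These lemmas are proved in Appendices A.1 and A.2.

### 5.3 Bounding the information in a transcript

Let $\mathsf{RR}$ flip each bit independently with probability $p=1/(1+e^{2\varepsilon})$.

**Lemma 9.** Let $S\le r$ and $d=D(S,\theta)$. There are distributions $P_+,P_-$ on $\{0,1\}^r$ such that:

1. $P_+(\mathbf0)\ge\theta$ and $P_-(\mathbf0)=0$.
2. Every polynomial of degree less than $d$ has the same expectation under both.
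3. If $x:=17\varepsilon^2S^2/(rd)\le1/2$, then $\mathrm{TV}(\mathsf{RR}(P_+),\mathsf{RR}(P_-))\le x^{d/2}$.

**Lemma 10.** In an $(\varepsilon,\delta)$-differentially private protocol, fix the entire input except the memberships of one item in $r$ of the sets. Drawing these memberships from $P$ rather than $Q$ changes the law of $\Pi$, in total variation, by at most

$$\mathrm{TV}(\mathsf{RR}(P),\mathsf{RR}(Q))+5r\delta/\varepsilon^2.$$

Summing Lemma 10 over the items would give a bound linear in $\rho$. The next lemma gives a quadratic bound, which produces the factor $\beta^{-1}$ in Theorem 1 and the factor $\sqrt u$ in Corollary 3.

**Lemma 11.** Let $\Pi_\rho$ be the law of the transcript under $\mathcal D_\rho$. Suppose that switching one item between $P_+$ and $P_-$ in either group of players, with the rest of the input fixed, changes the law of the transcript by at most $\zeta$ in total variation. Then

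$$\mathrm{KL}(\Pi_\rho\,\|\,\Pi_0)=O(\rho^2u\zeta).$$

These lemmas are proved in Appendices A.3 to A.5.

### 5.4 Putting things together

**Upper bound.** Take $R,S$ from Section 3. Apply Lemma 7 with

$$K=k,\qquad\theta=\beta/10,\qquad J=\max\{D(S,\theta),\lceil4\ell\rceil\}.$$

Fact 6(a) gives $J=O(\sqrt{S\ell})$. By (1),

$$\ln\|g\|_\infty=O\big(\Lambda+\sigma^2S\ell/R^2\big)=O\big(\Lambda+S\sqrt{\ell/R}\big)=O(\Lambda).$$

If $S<k$, then $S=R$ and $\ell=\ln(1/\beta)$, so $e^{-J}\le\theta$. In every case, therefore, $|h(s)|\le\theta$ for all $s\in[k]$.

Apply Lemma 8 with

$$\phi=\frac{1-g}{1-\theta},\qquad\kappa=\frac{1+\theta}{1-\theta}\le1+\frac\beta4,\qquad t=\frac{\beta}{128\kappa},\qquad B=e^{O(\Lambda)}.$$

The relative error is at most $\beta$. The additive error is $4tn\le\beta^{-1}e^{O(\Lambda)}\log(1/\eta)$, and there are $O(n\log^2u)$ cells. This proves part 1.

**Lower bound.** Let $\gamma\le1/3$ be a small absolute constant. In this argument the implied constants do not depend on $\gamma$. Put

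$$S_1=\lceil\gamma S\rceil\le r,\qquad\ell_1=\lceil\gamma^2\ell\rceil\le S_1,\qquad\theta=3^{-\ell_1}.$$

Take $P_\pm$ from Lemma 9 with parameters $S_1$ and $\theta$. By Fact 6(a),

$$d\ge c_0\sqrt{S_1\ell_1}\ge c_0\gamma^{3/2}\sqrt{S\ell}.$$

Since $r\ge k/3$, equation (1) gives

$$x=O\big(S_1^{3/2}/(\sigma^2\sqrt{\ell_1})\big)=O\big(\gamma^{-1}(S_1/R)^{3/2}\big).$$

We claim that $x\le S/(eR)$.

- If $\gamma S\ge1$, then $S_1\le2\gamma S$, so $x=O(\gamma^{1/2}(S/R)^{3/2})$. The claim holds when $\gamma$ is small.
- If $\gamma S<1$, then $S_1=1$, so $x=O(\gamma^{-1}R^{-3/2})$. The claim holds because $R\ge\sigma^{4/3}$, and $\sigma$ may be assumed large in terms of $\gamma$.

By Lemmas 9 and 10 and the assumption on $\delta$, the hypothesis of Lemma 11 holds with

$$\zeta=x^{d/2}+5e^{-\Lambda}\le6\exp(-\Omega(\gamma^{3/2}\Lambda)).$$

On the other hand, $p_0\ge3^{-1-\gamma^2\ell}$ and $\ell=O(\Lambda)$. For small $\gamma$ there is thus an absolute constant $c'\in(0,1)$ with

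$$\zeta/p_0^4=O(e^{-2c'\Lambda})\qquad\text{and}\qquad p_0^2\ge\sqrt\beta/9.$$

We now prove the following statement.

> $(\ast)$ If $\beta^{-2}\le u\le\beta^{-2}e^{c'\Lambda}$, no $(\varepsilon,\delta)$-differentially private protocol achieves $|\hat m-m|\le2\beta u$ with probability $2/3$ on every input.

Set $\rho=40\beta/p_0^2\le360\sqrt\beta$, which is at most $1/2$ for small $\beta$. The expectations of $m$ under $\mathcal D_\rho$ and $\mathcal D_0$ differ by $u\rho p_0^2/4=10\beta u$. Under either distribution $m$ has variance at most $u/4$, so it is within $2\beta u$ of its mean with probability at least $15/16$.

An estimate violating $(\ast)$ would be within $4\beta u$ of the respective mean with probability at least $2/3-1/16>3/5$. Hence $\mathrm{TV}(\Pi_\rho,\Pi_0)>1/5$. But Lemma 11 gives

$$\mathrm{KL}(\Pi_\rho\,\|\,\Pi_0)=O(\beta^2u\zeta/p_0^4)=O(e^{-c'\Lambda}).$$

For large $\Lambda$ this contradicts Pinsker's inequality, which proves $(\ast)$.

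Finally, restrict the protocol of part 2 to $u'=\lfloor\beta^{-2}e^{c'\Lambda}\rfloor$ items. Since $m\le u'$, statement $(\ast)$ forces $E>\beta u'\ge\beta^{-1}e^{c'\Lambda/2}$. ∎

## 6 Large Ratios and Other Distributed Settings

**Proof of Theorem 2.** Note that $\Gamma\ge1$ and $\sigma^2=\alpha^2\Gamma^3$.

For the upper bound, let $a=\alpha/8\ge2$. Apply Lemma 7 with

$$K=k,\qquad R=S=\lceil\alpha\Gamma^2\rceil,\qquad\theta=1-1/a,\qquad J=\lceil\sqrt{S/a}\rceil=O(\Gamma),$$

as Fact 6(b) permits. Then $\ln\|g\|_\infty=O(\Gamma)$. Since $e^{-J}\le\theta$, we have $|h(s)|\le\theta$ for all $s\ge1$. Apply Lemma 8 with $\phi=a(1-g)$, $\kappa=2a$, $t=1/(128\kappa)$ and $\eta=1/3$. The estimate $2\hat m$ has ratio $4\kappa=\alpha$ and additive error $8tn\le\alpha^3e^{O(\Gamma)}$.

For the lower bound, apply Lemma 9 with

$$r=k,\qquad S=\lceil\gamma\alpha\Gamma^2\rceil,\qquad\theta=1-1/(100\alpha),$$

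where $\gamma$ is a small constant. Here $S\le k$, because $\alpha\Gamma^2\le\sigma^{4/3}\le k$. Fact 6(b) gives $d=\Omega(\sqrt\gamma\,\Gamma)$. Hence, for large $\Gamma$, we have $x=O(\gamma^{3/2})\le1/e$. By Lemma 10, switching one item from $P_+$ to $P_-$ changes the law of the transcript by at most $\zeta:=6e^{-c'\Gamma}$, for a constant $c'\in(0,1)$.

Take $u'=\lfloor1/(10\zeta)\rfloor$ items, and draw them independently, either all from $P_+$ or all from $P_-$. Switching one item at a time shows that the two transcript laws are within distance $1/10$.

- Under $P_-$ we have $m=u'$. So $\hat m\ge u'-E$ with probability at least $2/3$.
- Under $P_+$, Markov's inequality gives $m\le u'/(10\alpha)$ with probability at least $9/10$. So $\hat m\le u'/10+E$ with probability at least $3/5$.

These two events cannot be disjoint, since $2/3-2/5>1/10$. Therefore $E\ge0.45u'\ge e^{c\Gamma}$. ∎

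**Proof of Corollary 3.** For every $\beta\le e^{-k}$, the quantity $\Lambda$ has the same value $\Lambda^*=k\ln(1+\varepsilon^{-2/3})$. For the upper bound, use Theorem 1(1) with $\beta=u^{-1/2}$. For the lower bound, use $(\ast)$ with $\beta=u^{-1/2}e^{c'\Lambda^*/2}$. The assumption on $u$ makes both values at most $\min\{c,e^{-k}\}$. ∎

**Proof of Corollary 4.** For the lower bound, split the players into $\lfloor k/H\rfloor$ groups of size at least $H$. Treat each group as one player, giving its set to one member. The complement of any group is an allowed coalition, and it sees the estimate and every message between groups. These data therefore form a private transcript, and Theorem 1(2) applies.

For the upper bound, let $K=\lceil k/H\rceil$. We distribute the noise in the standard way (see [12]). Geometric noise is the difference of two independent negative binomial variables of shape 1. Let each player use shape $K/k$ instead. The total noise is then a sum of $K$ geometric noises, and the noise of any $H$ players contains one geometric noise as an independent summand.

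The players add their sketches by additive secret sharing, modulo an integer large enough to make overflow unlikely. A coalition learns only the sum of the remaining sketches, so the protocol is private. Apply Lemma 7 with

$$R=S=\lceil K^{2/3}\rceil,\qquad\theta=\beta/10,\qquad J=\max\{D(S,\theta),\lceil\ln(1/\theta)\rceil\}=O(K^{1/3}).$$

This gives $\ln\|g\|_\infty=O(K^{1/3})$ and $|h(s)|\le\theta$ for all $s\ge1$. Now apply Lemma 8 as in Section 5.4. ∎

**Proof of Corollary 5.** The upper bound is Theorem 1(1) with privacy parameter $\varepsilon/k$.

For the lower bound, rescale the estimate to have ratio $\alpha=2$. Take $P_\pm$ from Lemma 9 with $r=S=k$ and $\theta=1-1/200$, so that $d=\Omega(\sqrt k)$. Fix the input except for the membership vector $b\in\{0,1\}^k$ of one item.

The probability of a transcript $v$ is a product over the players (see Appendix A.4). If it is not identically zero, we can write

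$$\Pr[v\mid b]=\Pr[v\mid\mathbf0]\prod_i(1+a_ib_i),$$

where the $a_i$ depend on $v$. User-level privacy gives $\sum_i|\ln(1+a_i)|\le\varepsilon$, and hence $\sum_i|a_i|\le2\varepsilon$.

Expand the product. Monomials of degree less than $d$ have equal means under $P_+$ and $P_-$. So the two transcript laws are within distance

$$\sum_{j\ge d}(2\varepsilon)^j/j!\le(k/\varepsilon)^{-\Omega(\sqrt k)}.$$

Taking this bound as $\zeta$, the test in the proof of Theorem 2 finishes the argument. ∎

## A Omitted proofs

### A.1 Undoing the noise (Lemma 7)

Let $q$ attain $d=D(S,\theta)$. Interpolate $q$ at the integers $0,a,\dots,da$, where $a=\lfloor S/d\rfloor\ge S/(2d)$. Since $|q|\le1$ at these points, every real $z$ satisfies

$$|q(z)|\le\sum_{j=0}^d\frac{(|z|+S)^d}{a^d\,j!\,(d-j)!}\le\big(4e(1+|z|/S)\big)^d.$$

With $\operatorname{sinc}y=(\sin y)/y$, define

$$h(z)=q(z)\operatorname{sinc}(8e^2z/R)^J.$$

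Then $h(0)=1$ and $|h(s)|\le\theta$ for $s\in[S]$. For real $z$,

$$|h(z)|\le\begin{cases}(8eR/S)^J&\text{if }|z|\le R,\\[2pt] (8e|z|/S)^J\,\big(R/(8e^2|z|)\big)^J=(R/(eS))^J&\text{if }|z|\ge R.\end{cases}$$

This gives the stated values of $h$, and $\|h\|_\infty\le(8eR/S)^J$ on the real line.

Let $\Delta f(z)=f(z+1)-2f(z)+f(z-1)$ and $\mu=1/(e^\varepsilon+e^{-\varepsilon}-2)\le\varepsilon^{-2}$. The mass function $\nu$ of geometric noise satisfies $\mu\Delta\nu(z)=\nu(z)$ for $z\ne0$. Since $\nu-\mu\Delta\nu$ sums to 1, it is the point mass at 0. Thus $1-\mu\Delta$ inverts convolution with $\nu$ on bounded functions, and

$$g=(1-\mu\Delta)^Kh$$

satisfies $\mathbb E\,g(s+N)=h(s)$. Each value of $g$ is an explicit combination of $2K+1$ values of $h$.

The function $h$ is entire, of exponential type at most $\omega=8e^2J/R$. Bernstein's inequality [23, Chapter 11] states that an entire function $f$ of type at most $\omega$ that is bounded on the real line satisfies $\|f'\|_\infty\le\omega\|f\|_\infty$ there. Hence $\|\Delta f\|_\infty\le\|f''\|_\infty\le\omega^2\|f\|_\infty$, and $\Delta f$ again has type at most $\omega$. Iterating gives

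$$\|g\|_\infty\le(1+\mu\omega^2)^K\|h\|_\infty\le e^{K\omega^2/\varepsilon^2}(8eR/S)^J.\qquad∎$$

### A.2 Concentration and choice of level (Lemma 8)

Put $\lambda_i=m/(2^in_i)$ and $v_i=1-e^{-\lambda_i}$. For $0\le y\le1/2$ we have $e^{-y-y^2}\le1-y\le e^{-y}$. So the probability that the union hits a given cell of level $i$ is within $\lambda_ie^{-\lambda_i}/n\le1/n\le t/(3\kappa)$ of $v_i$.

Let $O_i$ be the fraction of cells on level $i$ that the union hits. The indicators of these cells are negatively associated, so Hoeffding's inequality applies to them [9]. It gives $|O_i-\mathbb EO_i|\le t/(3\kappa)$, except with probability $2\exp(-2n_it^2/(9\kappa^2))$.

Given the hash function, $Z_i$ is an average of independent variables bounded by $B$, and its mean lies in $[O_i,\kappa O_i]$. It is within $t/3$ of that mean, except with probability $2\exp(-n_it^2/(18B^2))$.

The failure probabilities sum to at most $4\sum_{i\ge1}(\eta/5)^i\le\eta$. Outside these events,

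$$v_i-t\le Z_i\le\kappa v_i+t\qquad\text{for all }i.$$

At the last level $\lambda_i\le1/n$, so $Z_i\le1/4$ there and some level $i$ is selected. For this level $v_i\le1/4+t\le1/2$. The function $F(v)=-\ln(1-v)$ is increasing and 2-Lipschitz on $(-\infty,1/2]$, and $F(v_i)=\lambda_i\ge v_i$. Therefore

$$\lambda_i-2t\le F(Z_i)\le(2\kappa-1)\lambda_i+2t.$$

Multiply by $2^in_i$. It remains to bound the error term $2t\cdot2^in_i$.

- If $i=1$, it equals $4tn$.
- If $i>1$, then $Z_{i-1}>1/4$, so $\lambda_{i-1}\ge v_{i-1}\ge1/(8\kappa)$. Hence $\lambda_i\ge\lambda_{i-1}/4\ge1/(32\kappa)$, and the term is at most $64\kappa tm$. ∎

### A.3 Matching moments (Lemma 9)

Every polynomial $q$ of degree less than $d$ satisfies $|q(0)|\le\theta^{-1}\max_{s\in[S]}|q(s)|$. By the Hahn–Banach theorem, there is a function $\psi$ on $\{0,\dots,S\}$ with

$$\psi(0)=1,\qquad\sum_{s\ge1}|\psi(s)|\le1/\theta,\qquad\sum_s\psi(s)q(s)=0\quad\text{whenever }\deg q<d.$$

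The positive and negative parts of $\psi$ have the same mass, which is at most $1/\theta$. Normalize them to probability distributions. To sample from $P_\pm$, draw $s$ from the corresponding part and then draw a uniform vector of Hamming weight $s$. This gives property 1.

Given $s$, a product of $j$ distinct coordinates has mean $\binom sj/\binom rj$. This is a polynomial of degree $j$ in $s$, with values in $[0,(S/r)^j]$ for $s\in\{0,\dots,S\}$. Let $c_j$ be the difference of its expectations under $P_+$ and $P_-$. Then $c_j=0$ for $j<d$, which gives property 2, and $|c_j|\le(S/r)^j$ for all $j$.

The density of $\mathsf{RR}(b)$ with respect to $\mathsf{RR}(\mathbf0)$ is $\prod_i(1+b_i\chi_i)$. Under $\mathsf{RR}(\mathbf0)$ the $\chi_i$ are independent, with mean 0 and variance

$$\frac{(1-2p)^2}{p(1-p)}=4\sinh^2\varepsilon\le6\varepsilon^2.$$

The difference between the densities of $\mathsf{RR}(P_+)$ and $\mathsf{RR}(P_-)$ is $\sum_{T\subseteq[r]}c_{|T|}\prod_{i\in T}\chi_i$. By Cauchy–Schwarz and orthogonality,

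$$4\,\mathrm{TV}^2\le\sum_{j\ge d}\binom rj(6\varepsilon^2)^j(S/r)^{2j}\le\sum_{j\ge d}\Big(\frac{6e\varepsilon^2S^2}{rj}\Big)^j\le2x^d.\qquad∎$$

### A.4 A single item (Lemma 10)

Let $b\in\{0,1\}^r$ be the memberships, and view the protocol as a tree of partial transcripts. The probability of reaching a node $v$ factors as

$$\Pr[v\mid b]=f_0(v)\prod_{i=1}^rf_i(v,b_i).$$

Here $f_i(v,b_i)$ is the probability that the private coins of player $i$ are consistent with $v$. The factor $f_0$ accounts for the public coins and the other players. All factors equal 1 at the root. At each node, the speaker's factor is the sum of its values at the children, and the other factors do not change.

For $y\in\{0,1\}$ define

$$g_i(v,y)=\frac{(1-p)f_i(v,y)-pf_i(v,1-y)}{1-2p},$$

and for $y\in\{0,1\}^r$ put $G(v,y)=f_0(v)\prod_ig_i(v,y_i)$. Then

$$\Pr[v\mid b]=\mathbb E_{y\sim\mathsf{RR}(b)}G(v,y).$$

Moreover $G=1$ at the root, and $G(v,y)$ is the sum of its values at the children of $v$.

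Call a node *bad* if it is the first on its path at which some $g_i(v,y)$ is negative. The index $i$ is unique, because each message changes only one factor. Call a leaf *good* if its path contains no bad node. The bad nodes and good leaves form a cut of the tree, so

$$\sum_{v\text{ good}}G(v,y)\le1+M(y),\qquad\text{where }M(y)=\sum_{v\text{ bad}}\max\{0,-G(v,y)\}.\tag{2}$$

Let $\mathcal B_{i,y}$ be the set of bad nodes with $g_i(v,y)<0$. At these nodes $f_i(v,1-y)>e^{2\varepsilon}f_i(v,y)$. Fix the other bits, and let $\pi$ and $\pi'$ be the probabilities of reaching $\mathcal B_{i,y}$ when $b_i=1-y$ and $b_i=y$, respectively. Then

$$e^{2\varepsilon}\pi'\le\pi\le e^\varepsilon\pi'+\delta,\qquad\text{so}\qquad\pi'\le\pi\le\frac{\delta}{1-e^{-\varepsilon}}\le\frac{2\delta}\varepsilon.$$

Hence, for every $b$, a bad node is reached with probability at most $4r\delta/\varepsilon$.

On $\mathcal B_{i,y}$ we also have $|g_i(v,y)|\le\frac p{1-2p}f_i(v,1-y)\le f_i(v,1-y)/(2\varepsilon)$. The other factors of $G$ are nonnegative there, and averaging them over $\mathsf{RR}(b)$ recovers the corresponding factors $f_{i'}(v,b_{i'})$. Therefore

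$$\mathbb E_{y\sim\mathsf{RR}(b)}M(y)\le r\cdot\frac1{2\varepsilon}\cdot\frac{2\delta}\varepsilon=\frac{r\delta}{\varepsilon^2}.$$

Now consider the $\ell_1$ distance between the two transcript laws. Leaves that are not good contribute at most $8r\delta/\varepsilon$. On good leaves $G\ge0$, so by (2) they contribute at most

$$\sum_y\big|\mathsf{RR}(P)(y)-\mathsf{RR}(Q)(y)\big|\,(1+M(y))\le2\,\mathrm{TV}(\mathsf{RR}(P),\mathsf{RR}(Q))+2r\delta/\varepsilon^2.$$

Add the two contributions and divide by 2. ∎

### A.5 Many items (Lemma 11)

**One pair of signs.** Let $I(\rho,a,b)$ be the mutual information of signs $X,Y$ whose joint law is proportional to $(1+\rho XY)(1+aX)(1+bY)$. We claim that, for $0\le\rho\le1/2$ and $a,b\in[-1,1]$,

$$I(\rho,0,0)-I(\rho,a,b)\le O(\rho^2)\,\big(|\mathbb EX|+|\mathbb EY|\big).\tag{3}$$

We have $\mathbb EX=(a+\rho b)/(1+\rho ab)$ and $\mathbb EY=(b+\rho a)/(1+\rho ab)$. Hence $|a|+|b|\le3(|\mathbb EX|+|\mathbb EY|)$, and it suffices to bound the left side of (3) by $O(\rho^2)(|a|+|b|)$.

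If $|a|>1/2$ or $|b|>1/2$, this follows from $I(\rho,0,0)\le\rho^2$. Otherwise, note that $I$ is smooth on a neighborhood of $[-1/2,1/2]^3$. It is nonnegative and vanishes at $\rho=0$, so $\partial_\rho I$ also vanishes there. Thus

$$I(\rho,a,b)=\rho^2\int_0^1(1-z)\,\partial_\rho^2I(z\rho,a,b)\,dz.$$

The integrand is uniformly Lipschitz in $(a,b)$, which proves (3).

**Chain rule.** Now let $X,Y\in\{\pm1\}^u$ be the sign vectors of $\mathcal D_\rho$. All information quantities are taken under $\mathcal D_\rho$. The law of the transcript given $(X,Y)$ does not depend on $\rho$. It factors as $F_1(\Pi,X)F_2(\Pi,Y)$, because the two groups' inputs are drawn independently from $X$ and from $Y$. In particular, $X$ and $Y$ are independent given $\Pi$ under $\mathcal D_0$.

The relative entropy between the laws of $(X,Y,\Pi)$ under $\mathcal D_\rho$ and $\mathcal D_0$ equals $u\,I(\rho,0,0)$. Expand it by conditioning on $\Pi$. Since relative entropy to any product law is at least the mutual information,

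$$u\,I(\rho,0,0)\ge\mathrm{KL}(\Pi_\rho\,\|\,\Pi_0)+I(X;Y\mid\Pi).$$

With $W_j=(X_{<j},Y_{>j})$, the chain rule also gives

$$I(X;Y\mid\Pi)=\sum_jI(X_j;Y\mid\Pi,X_{<j})\ge\sum_jI(X_j;Y_j\mid\Pi,W_j).$$

Given $W_j$, the three objects $X_{>j}$, $Y_{<j}$ and $(X_j,Y_j)$ are independent. By the factorization, the law of $(X_j,Y_j)$ given $(\Pi,W_j)$ therefore has the form considered in (3). Combining these facts,

$$\mathrm{KL}(\Pi_\rho\,\|\,\Pi_0)\le O(\rho^2)\sum_j\mathbb E\Big[\big|\mathbb E[X_j\mid\Pi,W_j]\big|+\big|\mathbb E[Y_j\mid\Pi,W_j]\big|\Big].\tag{4}$$

**Bounding the biases.** Condition further on the signs and memberships of all items other than $j$. By Jensen's inequality, this can only increase the expectations in (4).

For each such fixing, the four laws of $\Pi$ given $(X_j,Y_j)$ are pairwise within distance $2\zeta$. Since $X_j$ is unbiased, its expected absolute posterior mean equals the total variation distance between the laws of $\Pi$ given $X_j=1$ and given $X_j=-1$. Both are mixtures of the four laws, so this distance is at most $2\zeta$. The same holds for $Y_j$. Substituting in (4) gives $\mathrm{KL}(\Pi_\rho\,\|\,\Pi_0)=O(\rho^2u\zeta)$. ∎
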